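\documentclass[preprint,12pt]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathbf e}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\begin{frontmatter}
\title{The Wiener norm controls the argument:\\
a Beurling--Helson theorem for a single power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the norm of a unimodular function in the Wiener algebra
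controls its argument. If $\psi$ is real and continuous, and $e^{i\psi}$
is the Fourier transform of a measure on $\R^d$ of total variation $K$,
then $\psi$ lies within $\exp(CK^{13}\log 2K)$ of an affine function,
where $C$ is absolute. The bound is optimal up to the power of $K$.
It follows that every continuous non-affine circle map $F$ satisfies
\[
 \norm{F^n}_{A(\T)}\ge c\left(\frac{\log|n|}{\log\log|n|}\right)^{1/13}
\]
for all sufficiently large $|n|$. Earlier lower bounds for general
continuous maps, including the recent solution of Kahane's conjecture,
hold only on average or along a subsequence. The proof is an induction
on the norm. It uses almost multiplicative Fourier multipliers, their
fractional powers, and an inclusion--exclusion identity for branches of
the argument. We also obtain a uniform version of Bohr's mean motion
theorem and a bound for the index of a Wiener--Hopf operator in terms
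of $L^1$ norms.
\end{abstract}
\end{frontmatter}

\section{Historical introduction and main results}\label{sec:intro}

Let $\T=\R/2\pi\Z$, and let $A(\T)$ be the Wiener algebra, with norm
$\norm f_A=\sum_k|\widehat f(k)|$. We allow the value $+\infty$ for this
sum. Call a continuous function $F$ on $\T$ with $|F|=1$ \emph{affine}
if $F(x)=e^{i(mx+b)}$ with $m\in\Z$ and $b\in\R$. The theorem of Beurling
and Helson~\cite{BH}, from 1953, says that the norms $\norm{F^n}_A$ are
unbounded unless $F$ is affine.

Kahane~\cite{KahaneICM} conjectured that even
$\norm{F^n}_A=o(\log|n|)$ forces $F$ to be affine.
Lebedev~\cite{LebedevBH} proved this with $\log|n|$ replaced by a power
of $\log\log|n|$. Konyagin and Shkredov~\cite{KS} reached
$(\log|n|)^{1/22-\varepsilon}$, and Sanders~\cite{Sanders} reached
$(\log|n|)^{1/8-\varepsilon}$. In October 2026, Ohrysko~\cite{Ohrysko}
proved the conjecture. He showed that, for non-affine $F$, the average
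of $\norm{F^n}_A$ over any $N$ consecutive integers is at least
$c_F\log N$ when $N$ is large.

All these proofs combine many different powers of $F$, and they give no
information about a prescribed power. Estimates for individual powers
are known for smooth maps: if $F$ is non-affine and of class
$C^{1,\alpha}$, then $\norm{F^n}_A\ge c_F|n|^{\alpha/(1+\alpha)}$;
see~\cite{LebedevSmooth}. For continuous maps,
Lebedev~\cite[Remark~5]{LebedevBH} asked whether the norms can stay
bounded along a subsequence, and he excluded this for absolutely
continuous maps. The problem of pointwise lower bounds is left open
in~\cite[Section~8.2]{Ohrysko}. Our first result gives such a bound, with
a rate that does not depend on the map.

\begin{theorem}[Lower bound for every power]\label{thm:powers}
There is an absolute constant $c>0$ with the following property.
If $F\in C(\T)$ is unimodular and not affine, then, for some $n_F$,
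\begin{equation}\label{eq:powers}
 \norm{F^n}_A\ge c\left(\frac{\log|n|}{\log\log|n|}\right)^{1/13}
 \qquad(n\in\Z,\ |n|\ge n_F).
\end{equation}
\end{theorem}

This follows from an inequality for one function, in which no powers
appear. Let $B(\R^d)$ be the Fourier--Stieltjes algebra, consisting of
the functions
\[
 u(x)=\int_{\R^d}e^{i\xi\cdot x}\dd\sigma(\xi),\qquad
 \norm u_B=|\sigma|(\R^d),
\]
where $\sigma$ is a finite complex measure. Its $2\pi\Z^d$-periodic
elements form $A(\T^d)$, with the same norm.

\begin{theorem}[The norm controls the argument]\label{thm:main}
There is an absolute constant $C_0$ such that the following holds with
\[
 E(K)=\exp\bigl(C_0K^{13}\log 2K\bigr).
\]
Let $d\ge1$, let $\psi:\R^d\to\R$ be continuous, and suppose that
$u=e^{i\psi}$ belongs to $B(\R^d)$. Then there is $a\in\R^d$ such that
\begin{equation}\label{eq:main}
 |\psi(x)-\psi(0)-a\cdot x|\le E(\norm u_B)\qquad(x\in\R^d).
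\end{equation}
\end{theorem}

That the left side of~\eqref{eq:main} is bounded for each fixed $u$ on
the line is classical. For almost periodic $u$ it is Bohr's theorem on
mean motion~\cite{Bohr}, and in general it follows from Taylor's
description of the invertible measures modulo exponentials~\cite{Taylor}.
The content of Theorem~\ref{thm:main} is an explicit bound in terms of
the norm alone. Any such bound must grow at least like $e^{cK}$. We do
not determine the best power of $K$; in particular, we do not reach
$c\log|n|$ in~\eqref{eq:powers}.

Here is the idea of the proof. Averaging $u$ over a suitable finite set
of translates lowers its norm and leaves it almost unimodular. After
normalization, the argument of such an average is controlled by
induction. However, averaging can erase narrow loops of $u$ around the
origin, and a single average may erase arbitrarily many of them. We
therefore use a whole family of Fourier multipliers derived from
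averages, and form an inclusion--exclusion combination $\Psi$ of $\psi$
and of the arguments of the damped functions. Outside an exceptional
set, $\Psi$ is within a bounded distance of a locally constant function.
The exceptional set is covered by a bounded number of sets, on each of
which the translates of $u$ are uniformly close to one another.
Connectedness of $\R^d$ then bounds the second differences of $\Psi$.

Several of these ideas have qualitative ancestors. The drop in norm
under weak limits of translates is the basis of the It\^o--Amemiya
proof~\cite{IA} of Cohen's idempotent theorem. Deformation by powers of
the modulus of a generalized character, and reduction to locally compact
groups by inclusion--exclusion, come from Taylor's work~\cite{Taylor}.
Induction on the norm with approximate structure is the scheme of the
quantitative idempotent theorem of Green and Sanders~\cite{GS}. No
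result of these papers is needed below; the proofs of both theorems are
self-contained.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:reduction} reduces Theorem~\ref{thm:main} to one
inductive step. Section~\ref{sec:hilbert} contains the covering lemmas.
The multipliers are constructed in Section~\ref{sec:damping}, the
exceptional set is estimated in Section~\ref{sec:exceptional}, and the
inductive step is completed in Section~\ref{sec:proof}.
Section~\ref{sec:consequences} deduces Theorem~\ref{thm:powers} and other
consequences. Section~\ref{sec:remarks} discusses the limits of the
results.

\section{Second differences and the inductive step}\label{sec:reduction}

The letter $C$ denotes absolute constants, which may change from line
to line, and $\N_0=\{0,1,2,\dots\}$.

\subsection{Reduction to an induction on the norm}

For a continuous $\psi:\R^d\to\R$, put
\[
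 \Delta(\psi)=\sup_{x,y,h}
 \bigl|\psi(x+h)-\psi(x)-\psi(y+h)+\psi(y)\bigr|\in[0,\infty].
\]
This quantity is subadditive and absolutely homogeneous. The following
lemma is due to Hyers~\cite{Hyers}.

\begin{lemma}\label{lem:hyers}
If $\Delta(\psi)<\infty$, there is $a\in\R^d$ with
$|\psi(x)-\psi(0)-a\cdot x|\le\Delta(\psi)$ for all $x$.
\end{lemma}
\begin{proof}
For $\phi=\psi-\psi(0)$ we have
$|\phi(x+h)-\phi(x)-\phi(h)|\le\Delta(\psi)$. Hence the functions
$\phi_k(x)=2^{-k}\phi(2^kx)$ satisfy
$|\phi_{k+1}-\phi_k|\le2^{-k-1}\Delta(\psi)$. Their uniform limit is
continuous and additive, hence linear, and lies within $\Delta(\psi)$
of $\phi$.
\end{proof}

\begin{proposition}[Inductive step]\label{prop:step}
Let $K\ge2$ be an integer, and let $u=e^{i\psi}$, with $\psi$ real and
continuous, satisfy $\norm u_B\le K$. Let $D\ge0$ be such that
$\Delta(\psi')\le D$ for every real continuous $\psi'$ with
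\[
 \norm{e^{i\psi'}}_B\le\norm u_B-\frac1{1024K}.
\]
Then
\[
 \Delta(\psi)\le e^{CK^9\log K}D+e^{CK^{13}\log K}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming
Proposition~\ref{prop:step}]
Let $K=\lceil\norm u_B\rceil+1$. Since $\norm u_B\ge1$, we have
$2\le K\le3\norm u_B$. For $0\le k\le1024K^2$, let $D_k$ be the supremum
of $\Delta(\psi')$ over all $\psi'$ with
$\norm{e^{i\psi'}}_B\le k/(1024K)$, an empty supremum being zero. Then
$D_0=0$ and
\[
 D_{k+1}\le e^{CK^9\log K}D_k+e^{CK^{13}\log K}.
\]
After $1024K^2$ steps we obtain $\Delta(\psi)\le e^{CK^{13}\log K}$,
with a larger $C$. Lemma~\ref{lem:hyers} gives~\eqref{eq:main}.
\end{proof}

\subsection{Standing notation}

Until the end of Section~\ref{sec:proof}, we fix $K$, $u$, $\psi$, and
$D$ as in Proposition~\ref{prop:step}. Let $\sigma$ be the measure
representing $u$, and write
\[
 \mu=|\sigma|,\qquad \nu=\mu\otimes\mu,\qquad
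 \gamma_x(\xi)=e^{i\xi\cdot x},\qquad
 d_\mu(x,y)=\int|\gamma_x-\gamma_y|\dd\mu.
\]
The pseudometric $d_\mu$ is translation invariant. Our parameters are
\begin{equation}\label{eq:parameters}
 \varepsilon=\frac1{10^6K^4},\quad N=\varepsilon^{-2},\quad
 \delta=4K^2\varepsilon,\quad \lambda=\frac1{128K},\quad R=50K.
\end{equation}
They satisfy $3\delta R<10^{-3}$ and $3K\delta\le\lambda/8$.

The image of $\sigma\otimes\overline\sigma$ under
$(\xi,\eta)\mapsto\xi-\eta$ has Fourier transform $|u|^2=1$, so it is the
unit mass at the origin. Thus
\begin{equation}\label{eq:unitary}
 \iint\phi(\xi-\eta)\dd\sigma(\xi)\dd\overline\sigma(\eta)=\phi(0)
\end{equation}
for every bounded continuous $\phi$.

\section{Covering lemmas in Hilbert space}\label{sec:hilbert}

In this section $V$ is a family of vectors in the closed unit ball of a
complex Hilbert space. Different members of the family may coincide as
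vectors.

We use one elementary observation twice. Suppose that $\norm a\le1$ and
$|\langle v-c,a\rangle|>\theta>0$. For some $\zeta\in\{\pm1,\pm i\}$ we
have $\operatorname{Re}\langle v-c,\zeta a\rangle>\theta/\sqrt2$.
Therefore one of the four points $c'=c+\theta\zeta a/\sqrt2$ satisfies
\begin{equation}\label{eq:move}
 \norm{v-c'}^2\le\norm{v-c}^2-\theta^2/2.
\end{equation}

\subsection{Finitely many linear tests}

The first lemma is the standard perceptron argument.

\begin{lemma}\label{lem:tests}
Let $\mathcal A$ be a finite subset of the unit ball and let $\theta>0$.
Then $V$ can be partitioned into at most
$(4|\mathcal A|+1)^{2/\theta^2}$ classes so that
$|\langle v-v',a\rangle|\le2\theta$ whenever $v,v'$ are in the same class
and $a\in\mathcal A$.
\end{lemma}
\begin{proof}
Given $v$, start from $c=0$. As long as $|\langle v-c,a\rangle|>\theta$
for some $a\in\mathcal A$, replace $c$ by a point $c'$
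satisfying~\eqref{eq:move}. This stops after at most $2/\theta^2$ steps,
each chosen among $4|\mathcal A|$ possibilities. Classify the vectors by
the final value of $c$.
\end{proof}

\subsection{Stars}

A sequence $(v_1,\dots,v_r)$ in $V$ is a \emph{star} with centre $c$ if
\[
 \norm{v_j-c}\le1,\qquad
 |\langle v_j-c,v_k-c\rangle|\le\varepsilon\quad(j\ne k).
\]
The next proof follows the pattern of the Erd\H{o}s--Rado sunflower lemma.

\begin{lemma}\label{lem:cover}
Suppose that a set $\mathcal C(v_1,\dots,v_r)\subset V$, called a cell,
is assigned to each star. Call a star \emph{free} if
$v_k\notin\mathcal C(v_1,\dots,v_j)$ whenever $1\le j<k\le r$. If there
is no free star of length $n$, then $V$ is covered by at most
$(5n)^{2\varepsilon^{-2}+1}$ cells.
\end{lemma}
\begin{proof}
We prove the following by induction on $k\ge0$. If $V'\subset V$ and $c$
satisfy $\norm{v-c}\le1$ and $\norm{v-c}^2<k\varepsilon^2/2$ for all
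$v\in V'$, then $V'$ is covered by at most $(5n)^k$ cells. The lemma is
the case $c=0$, $k=2\varepsilon^{-2}+1$.

For $k=0$ the set $V'$ is empty. For $k\ge1$, take a longest free star
$(v_1,\dots,v_r)$ in $V'$ with centre $c$; then $r<n$. If $v\in V'$ lies
in none of the cells $\mathcal C(v_1,\dots,v_j)$, $j\le r$, maximality
gives $|\langle v-c,v_j-c\rangle|>\varepsilon$ for some $j$.
By~\eqref{eq:move}, these vectors $v$ fall into at most $4n$ sets to which
the case $k-1$ applies. In total we use at most
$n+4n(5n)^{k-1}\le(5n)^k$ cells.
\end{proof}

We apply this lemma in $\mathcal H=L^2(\mu/K)$, whose unit ball contains
every Borel function bounded by one.

\begin{lemma}\label{lem:star}
Let $(v_1,\dots,v_N)$ be a star in $\mathcal H$ with centre $c$ and mean
$v=N^{-1}\sum_jv_j$. Then $\norm{v-c}_{\mathcal H}^2\le2\varepsilon$, and
\begin{equation}\label{eq:covariance}
 \int\Bigl|\frac1N\sum_{j=1}^Nv_j(\xi)\overline{v_j(\eta)}
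 -v(\xi)\overline{v(\eta)}\Bigr|\dd\nu(\xi,\eta)\le\delta.
\end{equation}
\end{lemma}
\begin{proof}
Expanding the square gives
$\norm{v-c}^2\le N^{-1}+\varepsilon\le2\varepsilon$. The kernel
in~\eqref{eq:covariance} equals
\[
 \frac1N\sum_j(v_j-c)\otimes\overline{(v_j-c)}
 -(v-c)\otimes\overline{(v-c)}.
\]
In $L^2(\nu/K^2)$, the first term has squared norm
$N^{-2}\sum_{j,k}|\langle v_j-c,v_k-c\rangle|^2\le2\varepsilon^2$, and the
second has norm at most $2\varepsilon$. Since $\nu/K^2$ has mass at most
one, the integral is at most $4K^2\varepsilon$.
\end{proof}

\section{Almost multiplicative damping functions}\label{sec:damping}

A \emph{damping function} is a continuous $\rho:\R^d\to[0,1]$ with
$\rho(0)=1$. We associate with it two kernels and two numbers:
\begin{gather*}
 p_\rho(\xi,\eta)=\rho(\xi)\rho(\eta),\qquad
 q_\rho(\xi,\eta)=\rho(\xi-\eta),\\
 \err(\rho)=\int|p_\rho-q_\rho|\dd\nu,\qquad
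 \loss(\rho)=\int(1-\rho)\dd\mu.
\end{gather*}
The Fourier transform of $\rho\sigma$ has norm $\norm u_B-\loss(\rho)$.
By~\eqref{eq:unitary}, its squared modulus is within $\err(\rho)$ of $1$.
Let
\[
 \mathcal G=\{\rho:\ \err(\rho)\le\delta,\ \loss(\rho)\ge\lambda\}.
\]

\begin{lemma}[Averages of translates]\label{lem:average}
Suppose that $(\gamma_{x_1},\dots,\gamma_{x_N})$ is a star in
$\mathcal H$ and that $d_\mu(x_j,x_k)>1/4$ for $j\ne k$. Put
$\chi=N^{-1}\sum_j\gamma_{x_j}$. Then $|\chi|\in\mathcal G$.
\end{lemma}
\begin{proof}
By~\eqref{eq:covariance},
\[
 \err(|\chi|)\le
 \int\bigl|\chi(\xi-\eta)-\chi(\xi)\overline{\chi(\eta)}\bigr|\dd\nu
 \le\delta.
\]
The Cauchy--Schwarz inequality gives
$\int|\gamma_{x_j}-\gamma_{x_k}|^2\dd\mu\ge1/(16K)$ for $j\ne k$. Since
\[
 1-|\chi|\ge\frac{1-|\chi|^2}2
 =\frac1{4N^2}\sum_{j,k}|\gamma_{x_j}-\gamma_{x_k}|^2,
\]
we obtain $\loss(|\chi|)\ge(1-N^{-1})/(64K)\ge\lambda$.
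\end{proof}

We shall need powers $\rho^s$ with $0<s<1$. A small value of $\err(\rho)$
does not control $\err(\rho^s)$, because of the region where $\rho$ is
small. The next proposition gives a finite family whose fractional
powers are almost multiplicative relative to any prescribed member of
$\mathcal G$.

\begin{proposition}\label{prop:family}
There are damping functions $\rho_1,\dots,\rho_J$, where
$0\le J\le e^{CK^8\log K}$, with the following properties. Write
$p_j=p_{\rho_j}$ and $q_j=q_{\rho_j}$.
\begin{enumerate}
\item[(i)] For each $j$, we have $\rho_j\ge\varepsilon$,
$\err(\rho_j)\le3\delta$, and $\loss(\rho_j)\ge\lambda/2$.
\item[(ii)] For each $\rho\in\mathcal G$, there is $j$ such that
\[
 \int q_\rho\,|p_j^s-q_j^s|\dd\nu\le\frac1{100}\qquad(0\le s\le1).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Regard $\mathcal G$ as a family in the unit ball of $\mathcal H$. Given
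a star of length $N$ in $\mathcal G$, let $\alpha$ be its mean. The kernel
$q_\rho$ and the number $\loss(\rho)$ are affine in $\rho$.
Hence~\eqref{eq:covariance} gives $\err(\alpha)\le2\delta$, and also
$\loss(\alpha)\ge\lambda$. The function $\tau=\max(\alpha,\varepsilon)$
then satisfies (i), because
\[
 \err(\tau)\le2\delta+3K^2\varepsilon\le3\delta,\qquad
 \loss(\tau)\ge\lambda-K\varepsilon\ge\lambda/2.
\]
Put $g=\min(1,|p_\tau-q_\tau|/q_\tau)$, and assign to the star the cell
\[
 \Bigl\{\rho\in\mathcal G:\ \int q_\rho\,g\dd\nu\le\frac1{100}\Bigr\}.
\]
To stars of other lengths assign the empty cell.

We claim that no star of length $2N$ is free. Let $\alpha$, $\tau$, and $g$
come from its first half, and let $\beta$ be the mean of its second half.
Both halves have the same centre, so Lemma~\ref{lem:star} gives
$\norm{\beta-\tau}_{\mathcal H}\le2\sqrt{2\varepsilon}+\varepsilon
\le3\sqrt\varepsilon$. Consequently,
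\[
 \int|p_\beta-p_\tau|\dd\nu\le2K\int|\beta-\tau|\dd\mu
 \le6K^2\sqrt\varepsilon=0.006.
\]
Since $q_\beta g\le|p_\tau-q_\tau|+|q_\beta-q_\tau|$, it follows that
\[
 \int q_\beta\,g\dd\nu\le2\err(\tau)+\err(\beta)+0.006
 \le8\delta+0.006<\frac1{100}.
\]
The left side is the average of $\int q_\rho g\dd\nu$ over the members
$\rho$ of the second half. One of them therefore lies in the cell of the
first half, which proves the claim.

By Lemma~\ref{lem:cover}, at most
$(10N)^{2\varepsilon^{-2}+1}\le e^{CK^8\log K}$ nonempty cells cover
$\mathcal G$. Let $\rho_1,\dots,\rho_J$ be the corresponding functions
$\tau$. For $p,q\in(0,1]$ and $s\in[0,1]$,
\[
 |p^s-q^s|\le\min\bigl(1,|(p/q)^s-1|\bigr)\le\min\bigl(1,|p-q|/q\bigr),
\]
and this gives (ii).
\end{proof}

\section{Fractional damping and the exceptional set}\label{sec:exceptional}

Fix the family from Proposition~\ref{prop:family}, and let
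$\ee_1,\dots,\ee_J$ be the standard basis of $\R^J$. If $J=0$, the sums,
products, and unions over $j$ below are empty. For $z\in[0,\infty)^J$,
write $|z|=\sum_jz_j$ and $\rho^z=\prod_j\rho_j^{z_j}$, and define $p^z$
and $q^z$ likewise. Put
\begin{align*}
 U(x,z)&=\int\gamma_x\,\rho^z\dd\sigma,\\
 Q(x;z,w)&=\iint\gamma_x(\xi-\eta)\,(p^zq^w)(\xi,\eta)
 \dd\sigma(\xi)\dd\overline\sigma(\eta).
\end{align*}
These functions are jointly continuous, since $\rho_j\ge\varepsilon$.
We have $U(x,0)=u(x)$ and, using~\eqref{eq:unitary} for the second identity,
\begin{equation}\label{eq:ends}
 Q(x;z,0)=|U(x,z)|^2,\qquad Q(x;0,z)=1.
\end{equation}
We pass from one of these expressions to the other by moving one
coordinate at a time. The change in a single move is
\begin{align*}
 T_j(x;s,z,w)&=Q(x;z+s\ee_j,w)-Q(x;z,w+s\ee_j)\\
 &=\iint\gamma_x(\xi-\eta)\,(p_j^s-q_j^s)\,p^zq^w
 \dd\sigma(\xi)\dd\overline\sigma(\eta).
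\end{align*}
For $s\ge1$ we have $|p_j^s-q_j^s|\le s|p_j-q_j|$, and hence
\begin{equation}\label{eq:large-s}
 |T_j(x;s,z,w)|\le3\delta s\qquad(s\ge1).
\end{equation}
The same inequality and~\eqref{eq:ends} give
\begin{equation}\label{eq:integer}
 \norm{\,|U(\cdot,z)|^2-1}_B\le\int|p^z-q^z|\dd\nu\le3\delta|z|
 \qquad(z\in\N_0^J).
\end{equation}

\subsection{The exceptional set}

For $s<1$ we control $T_j$ only at certain points $x$. Let
$\mathcal Z_r$ be the compact set of all $z\in[0,r]^J$ with at most $r$
nonzero coordinates. Define
\[
 O_j=\Bigl\{x:\ |T_j(x;s,z,w)|<\frac1{10}
 \text{ for all }s\in[0,1]\text{ and }z,w\in\mathcal Z_R\Bigr\}.
\]
These sets are open. Put $O=\bigcup_jO_j$ and $X=\R^d\setminus O$.

\begin{proposition}\label{prop:exceptional}
The set $X$ is covered by $L$ closed $d_\mu$-balls of radius $1/4$, where
$1\le L\le e^{CK^{13}\log K}$.
\end{proposition}
\begin{proof}
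We first partition $\R^d$ into at most $e^{CK^{13}\log K}$ classes so
that
\begin{equation}\label{eq:class}
 |Q(x;z,w)-Q(y;z,w)|\le\frac4{100}\qquad(z,w\in\mathcal Z_{R+1})
\end{equation}
whenever $x$ and $y$ are in the same class.

The partial derivatives of $Q$ in the coordinates of $z$ and $w$ are
bounded by $2K^2\log(1/\varepsilon)$. Let
$S=\lceil400(R+1)K^2\log(1/\varepsilon)\rceil$. Rounding the coordinates
of $z,w\in\mathcal Z_{R+1}$ down to multiples of $1/S$ changes $Q$ by at
most $1/100$. The number of rounded pairs $(z,w)$ is at most
\[
 \bigl(1+J(R+1)S\bigr)^{2(R+1)}\le e^{CK^9\log K}.
\]
For each pair, $K^{-2}Q(x;z,w)$ is the inner product in $L^2(\nu/K^2)$
of $\gamma_x(\xi-\eta)$ with a function that is bounded by one and does
not depend on $x$. Lemma~\ref{lem:tests}, with $\theta=1/(100K^2)$, now
gives the required partition.

Suppose that a class $V$ contains points $x_1,\dots,x_N$ as in
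Lemma~\ref{lem:average}. Let $\chi$ be as in that lemma, and choose $j$ by
Proposition~\ref{prop:family}(ii) for $\rho=|\chi|$. For $s\in[0,1]$ and
$z,w\in\mathcal Z_R$,
\[
 \Bigl|\frac1N\sum_{k=1}^NT_j(x_k;s,z,w)\Bigr|
 \le\int|\chi(\xi-\eta)|\,|p_j^s-q_j^s|\dd\nu\le\frac1{100}.
\]
By~\eqref{eq:class}, $|T_j(x;s,z,w)|\le9/100$ for every $x\in V$. Thus
$V\subset O_j$.

A class that meets $X$ therefore contains no such points. Apply
Lemma~\ref{lem:cover} to the family $(\gamma_x)_{x\in V}$, taking as the
cell of $(\gamma_{x_1},\dots,\gamma_{x_r})$ the set of $x\in V$ with
$d_\mu(x,x_r)\le1/4$. There is no free star of length $N$, so $V$ is
covered by at most $e^{CK^8\log K}$ balls. Summing over the classes
completes the proof.
\end{proof}

\subsection{Edges and squares on which the damped function has no zeros}

For $z\in\N_0^J$ and $1\le j\le J$, the \emph{edge} $[z,j]$ is the
oriented segment from $z$ to $z+\ee_j$. It is \emph{neutral} if
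\[
 z_j\ge1\qquad\text{or}\qquad\int\rho^z(1-\rho_j)\dd\mu\le\frac1{10}.
\]
It is \emph{admissible at $x$} if it is neutral or $x\in O_j$. Both
properties persist when $z$ is replaced by $z+w$ with $w\in\N_0^J$.

\begin{lemma}\label{lem:square}
Let $z\in\N_0^J$ and $|z|\le R-2$. If $[z,j]$ is admissible at $x$, then
$|U(x,\cdot)|\ge1/2$ on this edge. If $[z,j]$ and $[z,k]$ are admissible
at $x$ and $j\ne k$, the same bound holds on the square
$z+[0,1]\ee_j+[0,1]\ee_k$.
\end{lemma}
\begin{proof}
Let $y$ be a point of the edge or square. At most two coordinates of $y$
lie in $(0,1)$. If $y_l$ is one of them, then $z_l=0$, so either
$\int\rho^z(1-\rho_l)\dd\mu\le1/10$ or $x\in O_l$. In the first case,
replace $y_l$ by zero. This changes $U(x,y)$ by at most
$\int\rho^z(1-\rho_l)\dd\mu\le1/10$.

We arrive at a point $y'\in\mathcal Z_R$ with $|y'|\le R$ and
$|U(x,y)-U(x,y')|\le1/5$, such that $x\in O_l$ whenever $0<y'_l<1$. Pass
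from $Q(x;y',0)$ to $Q(x;0,y')$ one coordinate at a time.
Use~\eqref{eq:large-s} for the coordinates that are at least one, and the
definition of $O_l$ for those in $(0,1)$. By~\eqref{eq:ends},
\[
 \bigl||U(x,y')|^2-1\bigr|\le3\delta R+\frac2{10}<\frac14.
\]
Hence $|U(x,y)|\ge\sqrt3/2-1/5>1/2$.
\end{proof}

For an edge as in Lemma~\ref{lem:square}, let $\omega_x[z,j]$ be the
increment of a continuous argument of $U(x,\cdot)$ along it. This number
is continuous in $x$ on the open set where the edge is admissible. Since
$|\partial U/\partial z_j|\le K\log(1/\varepsilon)$,
\begin{equation}\label{eq:omega-bound}
 |\omega_x[z,j]|\le2K\log(1/\varepsilon).
\end{equation}
A continuous function without zeros on a square has a continuous argument
there. Thus, if $|z|\le R-3$ and both $[z,j]$ and $[z,k]$ are admissible
at $x$, then
\begin{equation}\label{eq:closed}
 \omega_x[z+\ee_j,k]-\omega_x[z,k]=\omega_x[z+\ee_k,j]-\omega_x[z,j].
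\end{equation}
For $j=k$ this is trivial.

\section{Proof of the bound for the argument}\label{sec:proof}

\subsection{An inclusion--exclusion identity}

Represent $z\in\N_0^J$ by the monomial $t^z$ in $\R[t_1,\dots,t_J]$. A
\emph{chain} is a finite formal real combination of edges. Its degree is
the largest $|z|$ among its edges $[z,j]$. Polynomials act on chains, and
chains have boundaries, by the linear extensions of
\[
 t^w[z,j]=[z+w,j],\qquad \partial[z,j]=t^z(t_j-1).
\]
Then $\partial(PH)=P\,\partial H$ for a polynomial $P$ and a chain $H$.
For both kinds of object, $\norm\cdot_1$ is the sum of the moduli of the
coefficients; it is submultiplicative.

Call $z\in\N_0^J$ \emph{reduced} if it can be reached from some $\ee_j$
by a path, possibly empty, of oriented edges that are not neutral. Along
each such edge $\loss(\rho^z)$ increases by more than $1/10$, and the loss
never exceeds $K$. Therefore every reduced $z$ satisfies
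\begin{equation}\label{eq:reduced}
 1\le|z|\le10K,\qquad \loss(\rho^z)\ge\lambda|z|/2.
\end{equation}

The polynomial $\prod_j(1-t_j)$ is, for every $j$, the boundary of a
chain of edges in the direction $j$. It has $2^J$ terms, which is far too
many for our purpose. Allowing neutral edges gives a much smaller
substitute. Put
\[
 M=(J+1)^{10K}\le e^{CK^9\log K}.
\]

\begin{lemma}\label{lem:Pi}
There are a polynomial $\Pi$ and chains $H_1,\dots,H_J$ such that:
\begin{enumerate}
\item[(i)] $\Pi-1$ is a combination of monomials $t^z$ with $z$ reduced,
and $\norm\Pi_1\le M$;
\item[(ii)] $\partial H_j=\Pi$, $\norm{H_j}_1\le3M^2$, and $H_j$ has
degree at most $20K$;
\item[(iii)] every edge of $H_j$ is neutral or has the form $[z,j]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma=t_1+\dots+t_J$. For a reduced $z$, let $I(z)$ be the set of
$j$ for which $[z,j]$ is neutral. It is nonempty because $z\ne0$. We have
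\begin{equation}\label{eq:triangular}
 |I(z)|\,t^z=\Sigma t^z-\sum_{j\in I(z)}\partial[z,j]
 -\sum_{j\notin I(z)}t^{z+\ee_j},
\end{equation}
and the exponents in the last sum are again reduced.
By~\eqref{eq:reduced}, that sum is empty when $|z|=10K$. We may therefore
define polynomials $P_z$ and chains $Y_z$ by downward induction on $|z|$:
\begin{align*}
 P_z&=\frac1{|I(z)|}\Bigl(t^z-\sum_{j\notin I(z)}P_{z+\ee_j}\Bigr),\\
 Y_z&=-\frac1{|I(z)|}\Bigl(\sum_{j\in I(z)}[z,j]
 +\sum_{j\notin I(z)}Y_{z+\ee_j}\Bigr).
\end{align*}
Induction and~\eqref{eq:triangular} give
\begin{equation}\label{eq:division}
 t^z=\Sigma P_z+\partial Y_z,\qquad
 \norm{P_z}_1,\ \norm{Y_z}_1\le(J+1)^{10K-|z|}.
\end{equation}
All exponents in $P_z$ are reduced. All edges of $Y_z$ are neutral and
start at reduced points. Set
\[
 \Pi=1-\sum_jP_{\ee_j},\qquad Y=\sum_jY_{\ee_j}.
\]
Then (i) holds and $\norm Y_1\le M$. Summing~\eqref{eq:division} over
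$z=\ee_1,\dots,\ee_J$ gives $\Sigma\Pi=\partial Y$.
Multiplying~\eqref{eq:division} by $\Pi$ then gives
$t_j\Pi=\partial(P_{\ee_j}Y+\Pi Y_{\ee_j})$. Since
$\Pi=t_j\Pi-(t_j-1)\Pi$, the chains
\[
 H_j=P_{\ee_j}Y+\Pi Y_{\ee_j}-\Pi\,[0,j]
\]
satisfy (ii) and (iii).
\end{proof}

\subsection{The combined argument}

By~\eqref{eq:integer}, $|U(x,z)|\ge0.99$ for all $x$ when $z\in\N_0^J$ and
$|z|\le R$. For each such $z$, fix a continuous argument $\psi_z$ of
$U(\cdot,z)$ on $\R^d$, with $\psi_0=\psi$. Write
\[
 \Pi^2=\sum_zc_zt^z,\qquad \Psi=\sum_zc_z\psi_z.
\]
Here $c_0=1$ and $\sum_z|c_z|\le M^2$.

\begin{lemma}\label{lem:lower}
If $z\ne0$ and $c_z\ne0$, then $\Delta(\psi_z)\le D$.
\end{lemma}
\begin{proof}
Such a $z$ is reduced or is a sum of two reduced points. The loss is
monotone in $z$, so~\eqref{eq:reduced} gives
$\loss(\rho^z)\ge\lambda|z|/4$. Let $f=U(\cdot,z)$ and $g=|f|^2-1$.
By~\eqref{eq:integer}, $\norm g_B\le3\delta|z|<10^{-3}$. The binomial
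series gives
\[
 \norm{(1+g)^{-1/2}}_B\le(1-\norm g_B)^{-1/2}\le1+3\delta|z|.
\]
Since $e^{i\psi_z}=f(1+g)^{-1/2}$ and $3K\delta\le\lambda/8$,
\[
 \norm{e^{i\psi_z}}_B
 \le\Bigl(\norm u_B-\frac{\lambda|z|}4\Bigr)(1+3\delta|z|)
 \le\norm u_B-\frac\lambda8.
\]
As $\lambda/8=1/(1024K)$, the hypothesis of Proposition~\ref{prop:step}
applies.
\end{proof}

\begin{lemma}\label{lem:glue}
There is a locally constant function $W:O\to\R$ such that
$|\Psi-W|\le M_1$ on $O$, where $M_1=6KM^3\log(1/\varepsilon)$.
\end{lemma}
\begin{proof}
Extend $\omega_x$ linearly to chains of degree at most $R-2$ whose edges
are admissible at $x$. If $x\in O_j$, then $\Pi H_j$ is such a chain, by
Lemma~\ref{lem:Pi}. Define
\[
 W_j(x)=\Psi(x)-\omega_x(\Pi H_j)\qquad(x\in O_j).
\]
By~\eqref{eq:omega-bound}, $|\Psi-W_j|\le M_1$.

Write $\Pi H_j=\sum b_{z,k}[z,k]$. Its boundary is $\Pi^2$, so
\[
 W_j(x)=\sum b_{z,k}
 \bigl(\psi_{z+\ee_k}(x)-\psi_z(x)-\omega_x[z,k]\bigr).
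\]
Each bracket is continuous on $O_j$ and takes values in $2\pi\Z$. Hence
$W_j$ is locally constant.

It remains to show that $W_j=W_k$ on $O_j\cap O_k$. If $H$ and $H'$ are
chains of degree at most $20K$ whose edges are admissible at $x$, then
\[
 \omega_x\bigl((\partial H)H'\bigr)=\omega_x\bigl((\partial H')H\bigr).
\]
Indeed, by bilinearity it suffices to treat two single edges, starting
at $w$ and $w'$. In that case the identity is~\eqref{eq:closed} at
$z=w+w'$, where $|z|\le40K\le R-3$. For $x\in O_j\cap O_k$, take $H=H_j$
and $H'=H_k$. Both have boundary $\Pi$, so
$\omega_x(\Pi H_k)=\omega_x(\Pi H_j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Fix $h\in\R^d$ and put $G(x)=\Psi(x+h)-\Psi(x)$. We bound the oscillation
of $G$ independently of $h$.

Suppose first that $d_\mu(x,y)\le1/4$ and $c_z\ne0$. For every
$v\in\R^d$ we have $|U(x+v,z)-U(y+v,z)|\le1/4$, so the quotient of these
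two numbers has positive real part. The continuous function
$v\mapsto\psi_z(x+v)-\psi_z(y+v)$ therefore stays in one interval of
length $\pi$. Comparing $v=0$ with $v=h$ and summing over $z$ gives
\begin{equation}\label{eq:ball}
 |G(x)-G(y)|\le\pi M^2\qquad\text{if }d_\mu(x,y)\le1/4.
\end{equation}

Let $X'=X\cup(X-h)$. If $X'$ is empty, then $W$ is constant on $\R^d$ and
the oscillation of $G$ is at most $4M_1$. Otherwise, given $x\notin X'$,
let $x'$ be a point of the closed set $X'$ nearest to $x$ in the
Euclidean distance. The half-open segment $[x,x')$ and its translate by
$h$ lie in $O$, and $W$ is constant on each. Lemma~\ref{lem:glue} and
continuity give $|G(x)-G(x')|\le4M_1$.

By Proposition~\ref{prop:exceptional} and translation invariance, $X'$
is covered by $2L$ balls of $d_\mu$-radius $1/4$. Together
with~\eqref{eq:ball}, this shows that every value of $G$ is within
$4M_1+\pi M^2$ of its value at one of the $2L$ centres. The range of $G$
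is an interval, so its length is at most $4L(4M_1+\pi M^2)$. Hence
\[
 \Delta(\Psi)\le4L(4M_1+\pi M^2)\le e^{CK^{13}\log K}.
\]
Finally, $\psi=\Psi-\sum_{z\ne0}c_z\psi_z$, and Lemma~\ref{lem:lower}
gives $\Delta(\psi)\le\Delta(\Psi)+M^2D$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Integer powers and further consequences}\label{sec:consequences}

\subsection{Rigidity from a single power}

A continuous unimodular function on $\T^d$ can be written as
$F(x)=e^{i(m\cdot x+\varphi(x))}$, with $m\in\Z^d$ and a real
$\varphi\in C(\T^d)$. We call $F$ affine if $\varphi$ is constant, and
write $\osc\varphi=\max\varphi-\min\varphi$.

\begin{corollary}\label{cor:single}
For every such $F$ and every integer $n\ne0$,
\begin{equation}\label{eq:single}
 \osc\varphi\le\frac{2}{|n|}\,E\bigl(\norm{F^n}_{A(\T^d)}\bigr).
\end{equation}
\end{corollary}
\begin{proof}
We may assume that $F^n\in A(\T^d)$. Apply Theorem~\ref{thm:main} to
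$\psi(x)=nm\cdot x+n\varphi(x)$. Since $\varphi$ is bounded, $a=nm$, and
so $|n|\,|\varphi(x)-\varphi(0)|\le E(\norm{F^n}_A)$ for all $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
Here $\osc\varphi>0$. Write $K=\norm{F^n}_A$. We may assume that
$K\le\log|n|$, since otherwise there is nothing to prove. For large
$|n|$, inequality~\eqref{eq:single} gives
\[
 \tfrac12\log|n|\le C_0K^{13}\log2K\le2C_0K^{13}\log\log|n|,
\]
which is~\eqref{eq:powers}.
\end{proof}

The same proof gives~\eqref{eq:powers} on every torus $\T^d$, with the
same constant $c$.

\subsection{Mean motion and the Wiener--Hopf index}

\begin{corollary}\label{cor:invertible}
Let $f$ be invertible in $B(\R^d)$, and put
$\kappa=\norm f_B\norm{f^{-1}}_B$. Then
\[
 f(x)=|f(x)|\,e^{i(a\cdot x+b+\theta(x))},
\]
where $a\in\R^d$, $b\in\R$, and $\theta$ is real and continuous with
$\sup|\theta|\le E(\kappa)/2$.
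\end{corollary}
\begin{proof}
The function $f/\overline f$ is unimodular and has norm at most $\kappa$.
Twice a continuous argument of $f$ is an argument of $f/\overline f$.
Apply Theorem~\ref{thm:main}.
\end{proof}

For almost periodic functions with absolutely convergent Fourier series,
this bounds the error term in Bohr's theorem independently of the
number and position of the frequencies.

\begin{corollary}\label{cor:index}
Let $k,l\in L^1(\R)$ satisfy $(1+\widehat k)(1+\widehat l)=1$, where
$\widehat k(x)=\int k(\xi)e^{i\xi x}\dd\xi$. Then the winding number $w$
of $1+\widehat k$ about the origin satisfies
\[
 |w|\le E\bigl((1+\norm k_{L^1})(1+\norm l_{L^1})\bigr).
\]
\end{corollary}
\begin{proof}
The argument of $1+\widehat k$ has finite limits at $\pm\infty$, which
differ by $2\pi w$. Thus $a=0$ in Corollary~\ref{cor:invertible}, and
$2\pi|w|\le2\sup|\theta|$.
\end{proof}

By Krein's theorem~\cite{Krein}, $|w|$ is the absolute value of the
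Fredholm index of the Wiener--Hopf operator
$g\mapsto g+\int_0^\infty k(\cdot-s)g(s)\dd s$ on $L^2(0,\infty)$.

\subsection{Homomorphisms from weighted algebras}

For a submultiplicative weight $w:\Z\to[1,\infty)$, let $A_w(\T)$ be the
algebra with norm $\sum_n|\widehat f(n)|w(n)$. The following statement is
proved in~\cite{Ohrysko} for weights with $w(n)=o(\log|n|)$. Our
hypothesis concerns only a subsequence, which may be arbitrarily sparse.

\begin{corollary}\label{cor:weights}
Suppose that
\[
 \liminf_{n\to+\infty}\frac{w(n)+w(-n)}{(\log n)^{1/14}}<\infty.
\]
Then every nonzero bounded homomorphism $T:A_w(\T)\to A(\T)$ is given by
$(Tf)(x)=f(mx+b)$ with $m\in\Z$ and $b\in\R$.
\end{corollary}
\begin{proof}
As $T1$ is a nonzero continuous idempotent, it equals $1$. The function
$F=T(e^{ix})$ satisfies $\norm{F^{\pm n}}_A\le\norm Tw(\pm n)$. Along a
subsequence these norms are $O((\log n)^{1/14})$. This forces $|F|=1$, and
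then $F$ is affine by Theorem~\ref{thm:powers}. The formula follows for
trigonometric polynomials, and for all $f$ by density.
\end{proof}

For example, let $w(n)-1$ be the word length of $n$ with respect to the
generators $\pm1$ and $\pm2^{2^j}$, $j\ge0$. Then $w(\pm2^{2^j})=2$, so the
corollary applies, although $w(n)\ge\sqrt{n/2}$ for $n=2^{2^j-1}$.

\section{Sharpness of the bounds and scope of the conclusions}\label{sec:remarks}

\subsection{What cannot be improved}

For the periodic function $\psi(x)=n|x|$, $|x|\le\pi$, one has
$\norm{e^{i\psi}}_A\asymp\log n$ and $\osc\psi=\pi n$;
see~\cite[Ch.~VI]{Kahane} or~\cite{Ohrysko}. Hence any bound in
Theorem~\ref{thm:main} is at least $e^{cK}$ for large $K$.

The supremum norm in~\eqref{eq:main} cannot be replaced by the algebra
norm. For $0<r<1$, the function $(e^{ix}-r)/(1-re^{ix})$ has norm
$1+2r\le3$. The periodic part of its argument is
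$2\sum_{k\ge1}k^{-1}r^k\sin kx$, whose norm $-2\log(1-r)$ is unbounded.

Nor can the condition $|u|=1$ be relaxed to a fixed two-sided bound for
$|u|$. To see this, fix a smooth unimodular function $b$ on $\R$ that
equals $1$ outside $[0,1]$ and winds once around the origin. For a
trigonometric polynomial $P(\theta)=\sum_kc_ke^{ik\theta}$, put
\[
 f_P(x)=1+\sum_kc_k\bigl(b(x-k)-1\bigr).
\]
The Fourier transform of $b-1$ decays rapidly, so
\begin{equation}\label{eq:transfer}
 \norm{f_P}_B\le1+C_b\norm P_{L^1(\T)},
\end{equation}
where Haar measure on $\T$ has mass one.

\begin{example}\label{ex:riesz}
Let $0<r\le1/2$. For every $n\ge1$ there is $f\in B(\R)$, equal to $1$
outside a compact set, with $1-2r^2\le|f|\le1$ and
$\norm f_B\le1+C_b/r$, that winds $n$ times around the origin.
\end{example}
\begin{proof}
We use a Riesz product in a way familiar from the theory of Sidon sets.
Take $f=f_P$, where
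\[
 P(\theta)=\frac1{2\pi r}\int_0^{2\pi}e^{-it}
 \prod_{j=1}^n\bigl(1+2r\cos(3^j\theta+t)\bigr)\dd t.
\]
Then $\norm P_{L^1}\le1/r$. The coefficients $c_k$ equal $1$ for
$k=3,3^2,\dots,3^n$ and lie in $[0,r^2]$ otherwise. On $[k,k+1]$ we have
$f=1-c_k+c_kb$. This loop is $b$ when $c_k=1$. In the other cases its
real part is at least $1-2r^2$, so it does not wind.
\end{proof}

This is why the proof measures the failure of multiplicativity against
$\mu\otimes\mu$, and not only in the supremum norm.

\subsection{The remaining gap}

We have not optimized the exponent $13$. It is natural to ask whether
Theorem~\ref{thm:main} holds with $E(K)=e^{CK}$. That would give
$\norm{F^n}_A\ge c\log|n|$ for all large $|n|$, the order that is known
on average from~\cite{Ohrysko}. It would also contain Littlewood's
conjecture, proved by Konyagin~\cite{Konyagin} and by McGehee, Pigno, and
Smith~\cite{MPS}. Indeed, if $P$ is a sum of $n$ distinct exponentials,
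then $f_P$ is unimodular and winds $n$ times, so~\eqref{eq:transfer} would
give $\norm P_{L^1}\ge c\log n$. The present argument proves only a fixed
power of the logarithm in both problems, and we leave the pointwise
bound $c\log|n|$ open.

\end{document}
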